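\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The Weyl problem outside a black hole]{Global rigidity and existence for the Weyl problem outside a black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Cohn-Vossen theorem in spaces of variable curvature: two isometric, equally oriented, strictly convex spheres coincide if they agree at three points, or to first order at one point. This holds in every Cartan--Hadamard $3$-manifold, and for the spheres enclosing the horizon of a Schwarzschild or anti-de Sitter--Schwarzschild space of any mass. We also embed every sphere satisfying Weyl's curvature condition around the horizon, for all masses below an explicit intrinsic bound. In Schwarzschild space the bound is optimal up to a universal factor. For black holes of higher genus we prove existence and uniqueness under the sharp lower curvature bound.
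\end{abstract}

\maketitle

\section{Introduction}

Weyl \cite{W} asked whether a sphere of positive Gauss curvature can always be realized as a convex surface in $\R^3$. The answer has two halves. Nirenberg \cite{N} and Pogorelov \cite{P} proved that the surface exists, and Cohn-Vossen \cite{CV} that it is unique up to a motion. Both halves hold in hyperbolic space \cite{P}. For nonnegative curvature see \cite{GLi,HZ} and, more recently, \cite{LS}.

Both halves are used in general relativity. The masses of Brown--York \cite{BY} and Wang--Yau \cite{WY} compare a surface with its isometric copy in a model space, and so does the positivity theorem of Shi and Tam \cite{ST}. For a surface around a black hole the natural model is Schwarzschild space, and the copy should enclose the horizon. This is the setting of the static quasi-local energy \cite{CWWY} and of the localized Penrose inequality of Lu and Miao \cite{LM}. One needs to know when such a copy exists and what determines it.

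With quasi-local mass in view, Li and Wang \cite{LW} studied the Weyl problem in the warped products
\begin{equation}\label{metric}
\bar g=\frac{dr^2}{f(r)^2}+r^2\sigma,\qquad r>r_h\ge0,
\end{equation}
where $f>0$ is smooth and $\sigma$ is the metric of the unit sphere. We identify this space with $\{|y|>r_h\}\subset\R^3$ by $y=r\Theta$, $\Theta\in\Sp$. A surface \emph{encloses the horizon} if it encloses $\{|y|\le r_h\}$. The main example is
\begin{equation}\label{AdS}
f^2=1+\kappa r^2-\frac{2m}{r},\qquad \kappa\ge0,\quad m\ge0,
\end{equation}
with $r_h$ the zero of $f$ (and $r_h=0$ if $m=0$). It is Schwarzschild space for $\kappa=0$ and AdS--Schwarzschild space for $\kappa>0$.

Li and Wang proved that the metrics of strictly convex spheres form an open set. They found that these spheres can be bent unless the ambient space is a space form. For \emph{round} metrics they restored rigidity by the centering condition
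\begin{equation}\label{center}
\int r\,\Theta\,dA=0 .
\end{equation}
Curvature estimates are due to Guan and Lu \cite{GL} and Lu \cite{Lu}. The other rigidity theorems in Schwarzschild space, by Chen and Zhang \cite{CZ} and by Li, Miao and Wang \cite{LMW}, assume that the mean curvatures agree as well as the metrics. Embeddings around the horizon have been obtained by perturbation \cite{CM,LW,LM}.

There is also the general theorem of Pogorelov \cite[Ch.~VI]{P}, reproved by Labourie \cite{La1}. It gives existence and uniqueness, with a prescribed $1$-jet at one point, when the Gauss curvature $K$ exceeds an upper bound for \emph{all} ambient sectional curvatures. In Schwarzschild space this means $K>1/(4m^2)$. The area is then less than that of the horizon, so no enclosing surface satisfies the hypothesis.

Our first result is a global rigidity theorem with no hypothesis on $K$. All surfaces and metrics are smooth. \emph{Strictly convex} means that the second fundamental form $h=\la\bar\nabla\nu,\cdot\ra$ of the outer unit normal $\nu$ is positive definite. Let $M\subset\R^3$ be an open set with compact, possibly empty, complement, and let $\bar g$ be any Riemannian metric on $M$.

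\begin{defi}
Let $X:\Sp\to M$ be an embedding which encloses $\R^3\setminus M$, with induced metric $g$. It has an \emph{expanding exterior} if there is a diffeomorphism $E$ from $\Sp\times[0,\infty)$ onto the closed region outside $X(\Sp)$ such that
$$E(\cdot,0)=X,\qquad \p_tE(\cdot,0)=\nu,$$
and the projection $\pi(E(p,t))=p$ to $(\Sp,g)$ satisfies $\|d\pi\|<1$ wherever $t>0$.
\end{defi}

\begin{theo}\label{three}
Let $X_1,X_2:\Sp\to M$ be strictly convex embeddings with expanding exteriors, which induce the same metric and the same orientation. If they agree at three points, or agree to first order at one point, then $X_1=X_2$.
\end{theo}

Every strictly convex sphere in a Cartan--Hadamard manifold has an expanding exterior. In $\R^3$ and $\mathbb H^3$ the theorem therefore contains the classical rigidity. The hypothesis also holds around a horizon, and this gives the following.

\begin{theo}\label{rigid}
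Suppose that $f'\ge0$ and $\int^\infty dr/f=\infty$ in \eqref{metric}; this includes \eqref{AdS} for all $m$ and $\kappa$. Let $g$ be any metric on $\Sp$ and let $p\in\Sp$.
\begin{enumerate}[(a)]
\item Two strictly convex isometric embeddings of $g$ enclosing the horizon differ by an element of $O(3)$ if and only if their radial functions $r$ have the same value and the same differential at $p$.
\item The space $\mathcal M(g)$ of these embeddings modulo $O(3)$ is a $3$-manifold, possibly empty. The map $r\mapsto(r(p),dr(p))$ is a homeomorphism of $\mathcal M(g)$ onto an open subset of $\R^3$.
\end{enumerate}
\end{theo}

So three parameters, the same number as the translations of $\R^3$, account for all the non-uniqueness found in \cite{LW}. This is true even for embeddings which are far apart and are not joined by a bending.

The second part of the paper concerns existence. For a metric on $\Sp$ with $K>-\kappa$, area $A$ and diameter $d$, put
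\begin{equation}\label{const}
D=\min K+\kappa,\qquad \lambda=\cosh(\sqrt\kappa\,d),\qquad \ell=\frac{\sqrt D\,A}{4\pi\lambda^5}.
\end{equation}

\begin{theo}\label{exist}
Let $g$ be a metric on $\Sp$ with $K>-\kappa$. If
\begin{equation}\label{mass}
0\le 2m\le \frac{1}{250}\,D\ell^3,
\end{equation}
then $g$ has a strictly convex isometric embedding in the space \eqref{AdS} which encloses the horizon and satisfies \eqref{center}. There is $m_0>0$, depending on $g$ and $\kappa$, such that for $m\le m_0$ it is the only such embedding up to $O(3)$.
\end{theo}

In Schwarzschild space the condition reads
$$2m\le\tfrac1{250}(\min K)^{5/2}(A/4\pi)^3 .$$
It involves no upper bound for $K$ and no derivative of $K$. The theorem becomes false if $1/250$ is replaced by any number greater than $1$, and this happens near every possible value of the scale invariant quantity $A\min K$ (Section \ref{secex}). I do not know the best constant, nor whether \eqref{center} determines the embedding for all masses, as the normalization in Theorem \ref{rigid} does.

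In higher genus the result is exact. The Kottler black holes are the metrics \eqref{metric} on $(r_h,\infty)\times\Sigma$ in which $\sigma$ is a hyperbolic metric on a closed surface $\Sigma$ and
\begin{equation}\label{Kottler}
f^2=-1+r^2-\frac{2m}{r},\qquad m\ge0 .
\end{equation}
The horizon $r=r_h$ has Gauss curvature $-1/r_h^2$.

\begin{theo}\label{genus}
Let $\Sigma$ be a closed oriented surface of genus at least two, let $m\ge0$, and let $g$ be a metric on $\Sigma$ with $K>-1/r_h^2$. There is exactly one pair of a hyperbolic metric $\sigma$ and a function $r>r_h$ on $\Sigma$ such that the graph of $r$ in the corresponding Kottler space is strictly convex and has induced metric $g$. The bound $-1/r_h^2$ is sharp.
\end{theo}

For $m=0$ this is the Fuchsian case of results of Gromov \cite{Gr}, Labourie \cite{La2} and Schlenker \cite{Sc}.

The classical proofs of rigidity use that the difference of the two second fundamental forms is a Codazzi tensor. This fails in variable curvature. We count instead the points $p$ at which one of $X_1(p)$, $X_2(p)$ lies on the outgoing ray of the other. The algebraic count is $2$, and every such point counts positively. Positivity of a fixed point index is used in a similar way by He and Schramm \cite{HS} for circle packings. Our projections $\pi$ are retractions of the type introduced by Sharafutdinov \cite{Sh}. At a point of contact we use the averaging of two isometric surfaces, which goes back to Cohn-Vossen and Pogorelov, and Vekua's treatment of bending fields \cite{V}.

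Section 2 collects the formulas for warped products. Section 3 proves Theorem \ref{three}, and Section 4 constructs the expanding exteriors. Sections 5 and 6 treat openness and closedness. Sections 7 and 8 prove Theorems \ref{exist} and \ref{genus}. Section 9 contains the example.

\section{Convex surfaces in warped product spaces}

In this section $\sigma$ is any metric on a closed surface $\Sigma$, with Gauss curvature $K_\sigma$. Define functions $s$ and $\Phi$ of $r$ by $ds=dr/f$ and $d\Phi=r\,ds$. Then $\bar g=ds^2+r^2\sigma$ and $\bar\nabla^2\Phi=f\bar g$. For a surface with induced metric $g$ and unit normal $\nu$ put
$$w=\la\nu,\p_s\ra,\qquad \varphi=rw .$$
On the surface,
\begin{equation}\label{hess}
w^2=1-|\nabla s|^2,\qquad \nabla^2\Phi=fg-\varphi h,\qquad d\varphi=h(\nabla\Phi,\cdot).
\end{equation}
Write $\det h$ for the product of the principal curvatures. The Gauss equation is
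\begin{equation}\label{gauss}
K=\det h+w^2\,\frac{K_\sigma-f^2}{r^2}-(1-w^2)\frac{ff'}{r}.
\end{equation}
If $K_\sigma=\varepsilon=\pm1$ and $f^2=\varepsilon+\kappa r^2-2m/r$ with $m\ge 0$, it becomes
\begin{equation}\label{gauss2}
\det h=K+\kappa-\frac{m}{r^3}(3w^2-1)\ \ge\ K+\kappa-\frac{2m}{r^3}.
\end{equation}

\begin{lemm}\label{star}
A closed strictly convex surface with $\varphi\ge0$ satisfies $\varphi\ge\min r$. A strictly convex sphere enclosing the horizon of \eqref{metric} has $\varphi\ge0$, and is a radial graph.
\end{lemm}

\begin{proof}
At a minimum of $\varphi$, \eqref{hess} gives $\nabla\Phi=0$, so $\varphi=r$ there. This proves the first claim.

For the second, choose $r_0\in(r_h,\min r)$ and consider the compact region between $\{r=r_0\}$ and the surface. Take a shortest path in this region from a point $q$ of the surface to $\{r=r_0\}$. By strict convexity it does not touch the surface again. So it is a geodesic which meets $\{r=r_0\}$ orthogonally, that is, a radial segment. Hence $\varphi(q)\ge0$. Now $\varphi>0$, so the projection $\Theta$ to $\Sp$ is a local diffeomorphism, and therefore a diffeomorphism.
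\end{proof}

Fix a metric $g$ on $\Sigma$. Call a function $r:\Sigma\to(r_h,\infty)$ \emph{admissible} if $|\nabla s|<1$ and $fg-\nabla^2\Phi>0$. It defines a metric
$$\sigma[r]=r^{-2}(g-ds^2).$$
In the warped product with fiber $\sigma[r]$, the graph of $r$ has induced metric $g$, and it is strictly convex by \eqref{hess}. So the Weyl problem is the equation
\begin{equation}\label{darboux}
K_{\sigma[r]}=\varepsilon
\end{equation}
for an admissible function. By \eqref{hess} and \eqref{gauss}, $K_{\sigma[r]}$ is a second order operator of Monge--Amp\`ere type, elliptic at admissible functions. On the sphere, a solution with $\varepsilon=1$ gives the embedding $r\Theta$, where $\Theta$ is an isometry from $\sigma[r]$ to the unit sphere. Thus $\mathcal M(g)$ is the set of admissible solutions of \eqref{darboux}.

We also need the second fundamental form of a graph in terms of $\sigma$. Let $U=U(r)$ satisfy $dU=-r^{-2}ds$. The usual formula $h=w(-\nabla_\sigma^2s+2r^{-1}f\,ds^2+rf\sigma)$ becomes $h=r^2w(\nabla^2_\sigma U+r^{-1}f\sigma)$. Hence
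\begin{equation}\label{graph}
\begin{gathered}
\det h=w^4\det{}_\sigma\Big(\nabla_\sigma^2U+\frac fr\sigma\Big),\\
dA=\frac{r^2}{w}\,dA_\sigma,\qquad \frac1{w^2}=1+r^2|dU|_\sigma^2 .
\end{gathered}
\end{equation}

\section{The global rigidity}

Let $X_1,X_2$ be strictly convex embeddings with expanding exteriors $E_1,E_2$, which induce the same metric $g$ and the same orientation. Orient $\Sp\times\R$ so that $E_1$ and $E_2$ preserve orientation. Using the linear structure of $\R^3$, define a continuous map $F:\Sp\times\R\to\R^3$ by
\begin{equation}\label{F}
F(p,t)=\begin{cases}E_1(p,t)-X_2(p),& t\ge0,\\ X_1(p)-E_2(p,-t),& t\le0 .\end{cases}
\end{equation}
The \emph{index} of an isolated zero is the local degree of $F$.

\begin{lemm}\label{total}
The zero set of $F$ is compact. If all zeros are isolated, their indices add up to $2$.
\end{lemm}

\begin{proof}
Let $B\subset\R^3$ be a closed ball containing both surfaces. For all large $T$ the spheres $E_a(\cdot,T)$ lie outside $B$. This gives compactness. Contract $X_2$ within $B$ to a point enclosed by $X_1$. We see that $F(\cdot,T):\Sp\to\R^3\setminus\{0\}$ has degree $1$. In the same way $-F(\cdot,-T)$ has degree $1$, so $F(\cdot,-T)$ has degree $-1$. The sum of the indices is $1-(-1)$.
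\end{proof}

\begin{lemm}\label{off}
A zero $(p,t)$ with $t\ne0$ is isolated and has index $1$.
\end{lemm}

\begin{proof}
If $t>0$, then $p$ is a fixed point of $\pi_1\circ X_2$. The differential $S$ of this map at $p$ has norm less than $1$, because $X_2$ is isometric. If $t<0$, the same holds for the differential $S'$ of $\pi_2\circ X_1$. In the two cases,
$$(dE_1)^{-1}dF=\begin{pmatrix}I-S&0\\ *&1\end{pmatrix},\qquad (dE_2)^{-1}dF=\begin{pmatrix}S'-I&0\\ *&1\end{pmatrix}.$$
The upper blocks are $2\times2$, so both determinants are positive.
\end{proof}

Now let $(p,0)$ be a zero, so that $X_1(p)=X_2(p)=q$. We may compute the difference \eqref{F} in any oriented chart at $q$. Indeed, a change of chart multiplies $F$ by a continuous matrix of positive determinant. Use normal coordinates of $\bar g$ at $q$ and of $g$ at $p$. If $h^1,h^2$ and $\nu_1,\nu_2$ are the second fundamental forms and the normals, then
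\begin{equation}\label{taylor}
\p_{ij}X_a(0)=-h^a_{ij}(0)\,\nu_a(0),\qquad F=X_1-X_2+t\nu_\pm+O(t^2).
\end{equation}
Here and below, the subscript $\pm$ means $1$ for $t\ge0$ and $2$ for $t<0$. Let $R$ be the rotation of $T_qM$ with $dX_2(p)=R\,dX_1(p)$ and $\nu_2(p)=R\nu_1(p)$.

There are three cases. In each we give positive weights to the variables and to the components of $F$. The correspondingly rescaled maps converge locally uniformly to a weighted homogeneous map $F^0$, the \emph{leading part}. If $F^0$ vanishes only at the origin, then the zero of $F$ is isolated and its index is the degree of $F^0$.

\begin{lemm}\label{twist}
If $R\ne I$ and its axis is not tangent to $X_1$ at $p$, the zero is isolated and has index $1$.
\end{lemm}

\begin{proof}
Let $e$ span the axis, and identify $T_p\Sp$ with the plane $\nu_1^\perp$. With all weights equal to one,
$$F^0(x,t)=(I-R)x+t\nu_\pm .$$
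We have $e\cdot\nu_1=e\cdot\nu_2\neq0$. So $F^0=0$ forces $t=0$, and then $x=0$. This remains true while $\nu_2$ is moved along a segment to $\nu_1$. The resulting linear map is invertible. Its determinant is $\det(I-PR)$ on $\nu_1^\perp$, where $P$ is the orthogonal projection to this plane. It is positive, since $\|PR\|\le1$.
\end{proof}

\begin{lemm}\label{hinge}
If $R\ne I$ and its axis is tangent to $X_1$ at $p$, the zero is isolated and has index $2$.
\end{lemm}

\begin{proof}
Choose the coordinates $(x,y)$ on $\Sp$ so that $e_1=\p_xX_1(0)$ spans the axis. Put $e_2=\p_yX_1(0)$ and $e_3=\nu_1(0)$, and let $c_a=h^a_{11}(0)>0$. Give $x,y,t$ the weights $1,2,2$. Give the $e_1$ component of $F$ the weight $3$, and the other two the weight $2$.

The curve $X_a(x,0)=xe_1-\frac12c_ax^2\nu_a(0)+O(x^3)$ has unit speed for $\bar g$. Since it is radial to first order, its coordinate speed is $1+O(x^3)$. Hence its $e_1$ component is $x-\frac16c_a^2x^3+O(x^4)$. By \eqref{taylor}, the terms of $X_a\cdot e_1$ which contain $y$ have weight at least $4$. Also $\nu_a\cdot e_1=c_ax$ up to terms of weight at least $2$. So, with the normals taken at $p$,
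$$F^0=\Big(\frac{c_2^2-c_1^2}{6}x^3+c_\pm tx\Big)e_1+y(I-R)e_2+t\nu_\pm+\frac{x^2}{2}(c_2\nu_2-c_1\nu_1).$$
The basis $e_1$, $(I-R)e_2$, $(I-R)e_3=\nu_1-\nu_2$ is orthogonal and positively oriented. The last coordinates of $\nu_1$ and $\nu_2$ in it are $\frac12$ and $-\frac12$. In this basis
$$F^0=\Big(\frac{c_2^2-c_1^2}{6}x^3+c_\pm tx,\quad y+G(x,t),\quad \frac{|t|}2-\frac{c_1+c_2}{4}x^2\Big),$$
where $G(0,0)=0$. The last two components vanish on two curves, parametrized by $x$, on which $t=\pm\frac12(c_1+c_2)x^2$. Along them the first component equals
$$\tfrac16(c_1+c_2)(2c_1+c_2)\,x^3\qquad\text{and}\qquad-\tfrac16(c_1+c_2)(c_1+2c_2)\,x^3,$$
respectively. So $F^0$ vanishes only at the origin, and $(1,0,0)$ has one preimage on each curve. The Jacobian there is $\frac12\operatorname{sgn}t$ times the $x$-derivative of the displayed cubic. It is positive in both cases.
\end{proof}

\begin{lemm}\label{tangent}
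If $R=I$, then either $X_1=X_2$ near $p$, or the zero is isolated and has index at least $3$.
\end{lemm}

\begin{proof}
Write $x=(x^1,x^2)$ for the coordinates on $\Sp$, and put
$$Y=\tfrac12(X_1+X_2),\qquad\tau=X_1-X_2=O(|x|^2).$$
Near $p$ the map $Y$ is an immersion. Let $\la\,,\ra$ denote $\bar g$ at the point $Y(x)$, and let $n$ be the unit normal of $Y$ with $n(0)=\nu_1(0)$. Set
$$\omega_j=\la\tau,\p_jY\ra,\qquad\phi=\la\tau,n\ra .$$
The first derivatives of $\bar g$ vanish at $q$. So $\bar g(X_a)-\bar g(Y)$ can be written as a linear expression in $\tau$ whose coefficients are smooth and vanish at $x=0$. Since $X_1$ and $X_2$ induce the same metric, the same is true of
$$\la\p_iX_1,\p_jX_1\ra-\la\p_iX_2,\p_jX_2\ra=\la\p_i\tau,\p_jY\ra+\la\p_j\tau,\p_iY\ra .$$
Together with \eqref{taylor} this gives a linear system with smooth coefficients,
\begin{equation}\label{CR}
\p_i\omega_j+\p_j\omega_i=-b_{ij}\phi+c_{ij}^{\,l}\,\omega_l,\qquad b(0)=h^1(0)+h^2(0)>0 .
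\end{equation}

Regard $\omega$ as a $1$-form and pass to oriented isothermal coordinates $z$ for $b$. The system keeps its form. Its trace-free part says that $\zeta=\omega_1+i\omega_2$ satisfies $|\p_{\bar z}\zeta|\le C|\zeta|$. By the similarity principle \cite{V}, $\zeta$ is a holomorphic function times a continuous nonvanishing function. If $\zeta\equiv0$, then $\phi\equiv0$ by \eqref{CR}, and $X_1=X_2$ near $p$.

Otherwise, in the original coordinates, $\omega=\omega^0+O(|x|^{k+1})$. Here $\omega^0$ is a homogeneous polynomial map of degree $k$, which vanishes only at the origin and has winding number $k$. By \eqref{CR}, $\phi=\phi^0+O(|x|^k)$, where $\phi^0$ is homogeneous of degree $k-1$ and
\begin{equation}\label{CR0}
\p_i\omega^0_j+\p_j\omega^0_i=-b_{ij}(0)\,\phi^0 .
\end{equation}
Since $\tau=O(|x|^2)$, we have $k\ge2$. Then $\omega^0$ is not a Killing field of the plane, so $\phi^0\not\equiv0$. Using $\tau=O(|x|^2)$ again, we get $k\ge3$.

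We have $\p_j\tau=\p_j\phi^0\,n(0)+O(|x|^{k-1})$ and $\la\nu_a,\p_jX_a\ra=O(|\tau|)=O(|x|^{k-1})$. Therefore
$$\la\nu_1,\p_jY\ra=-\tfrac12\p_j\phi^0+O(|x|^{k-1}),\qquad\la\nu_2,\p_jY\ra=\tfrac12\p_j\phi^0+O(|x|^{k-1}).$$
Give $x$ the weight $1$ and $t$ the weight $k-1$. Take $\la F,\p_1Y\ra$, $\la F,\p_2Y\ra$, $\la F,n\ra$ as the components of $F$, with weights $k,k,k-1$. This does not change the index. The term $O(t^2)$ has weight $2k-2>k$, so
$$F^0=\Big(\omega^0-\frac{\eta}{2}|t|\,d\phi^0,\ \ \phi^0+t\Big),$$
where $\eta=1$ if $k=3$ and $\eta=0$ if $k>3$.

We claim that this map vanishes only at the origin for every $\eta\in[0,1]$. At a zero, $t=-\phi^0$. Evaluate the $1$-form in the first entry on the vector $x$. By Euler's identity and \eqref{CR0},
$$\phi^0\Big(\frac{b_{ij}(0)x^ix^j}{2k}+\frac{\eta(k-1)}{2}|\phi^0|\Big)=0 .$$
So $\phi^0(x)=0$. Then $t=0$ and $\omega^0(x)=0$, which gives $x=0$. The degree can thus be computed at $\eta=0$, where it equals $k$.
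\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Suppose $X_1\neq X_2$. At a limit point of the interior of $\{X_1=X_2\}$ we have $R=I$, and the zero of $F$ is not isolated. By Lemma \ref{tangent} this interior is closed, hence empty. By Lemmas \ref{off}--\ref{tangent}, all zeros of $F$ are then isolated and have positive index. Three common points, or one point of first order contact, contribute at least $3$. This contradicts Lemma \ref{total}.
\end{proof}

\section{The rigidity in warped product spaces}

\begin{prop}\label{expand}
The following surfaces have expanding exteriors:
\begin{enumerate}[(i)]
\item strictly convex embedded spheres in a Cartan--Hadamard $3$-manifold;
\item strictly convex embedded spheres enclosing the horizon of \eqref{metric}, when $f'\ge0$ and $\int^\infty dr/f=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The surface bounds a convex body, so $E(p,t)=\exp_{X(p)}(t\nu)$ is a diffeomorphism onto the exterior. For a tangent vector $v\neq0$ of $\Sp$, the Jacobi field $J=dE(v)$ is orthogonal to $\p_tE$. The function $|J|^2$ is convex in $t$, with initial derivative $2h(v,v)>0$. Hence $|J|>|v|$ for $t>0$.

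(ii) In the isotropic coordinates $z=\Theta\exp\int dr/(rf)$, the space is a spherical shell and $\bar g=r^2|z|^{-2}|dz|^2$. Let $k_i$ and $k_i^E$ be the principal curvatures of a surface for $\bar g$ and for $|dz|^2$. The formula for a conformal change gives
\begin{equation}\label{dilate}
rk_i=|z|\,k_i^E+(f-1)\,w .
\end{equation}
By Lemma \ref{star} our surface $\Sigma$ is a radial graph, with $w\ge w_0>0$. The parts of the dilates $\mu\Sigma$, $\mu\ge1$, which lie in the shell foliate the exterior. A dilation preserves $|z|k_i^E$ and $w$, and does not decrease $f$. By \eqref{dilate}, every leaf is strictly convex.

Let $E$ be the flow, starting from $\Sigma$, of the unit normal field of this foliation. Along it $s$ increases at a rate between $w_0$ and $1$. So forward trajectories exist for all time, and every backward trajectory reaches $\Sigma$. Hence $E$ is a diffeomorphism onto the exterior.

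The field $\bar\nabla\mu/|\bar\nabla\mu|^2$ has the same trajectories. Its flow carries leaves to leaves, and changes their metrics at the rate $2h/|\bar\nabla\mu|>0$. Thus, for $\mu>1$, the map $d\pi$ strictly shortens nonzero vectors tangent to a leaf. It annihilates the normal, so $\|d\pi\|<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(a)]
Write $X_a=r_a\Theta_a$. The condition is clearly necessary. Suppose that $r_1$ and $r_2$ have the same $1$-jet at $p$. Then $\sigma[r_1]=\sigma[r_2]$ at $p$. So there is $Q\in O(3)$ such that $Q\Theta_2$ and $\Theta_1$ have the same $1$-jet at $p$. Then $QX_2$ and $X_1$ agree to first order at $p$. Their outer normals agree there too, since both have $w>0$. So they induce the same orientation. By Proposition \ref{expand} and Theorem \ref{three}, $QX_2=X_1$.
\end{proof}

Li and Wang constructed off-center spheres of constant curvature with an axis of symmetry. We can now see that the symmetry is forced.

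\begin{coro}
Under the assumptions of Theorem \ref{rigid}, a strictly convex sphere of constant Gauss curvature enclosing the horizon is a surface of revolution. It is determined up to $O(3)$ by its curvature and by $\min r$.
\end{coro}

\begin{proof}
Let $p$ be a minimum point of $r$. Precomposing the embedding with an intrinsic rotation about $p$ preserves the $1$-jet of $r$ at $p$. By Theorem \ref{rigid}(a), this rotation is induced by an ambient one. For the second claim, identify two such spheres by an isometry which matches minimum points of $r$.
\end{proof}

\section{The linearized problem and the openness}

The results of this section are a scalar version of the linear theory in \cite{LW}, in a form which allows the mass to vary.

\begin{lemm}\label{adjoint}
Let $r$ be an admissible solution of \eqref{darboux}, and let $\sigma=\sigma[r]$. Let $L\phi$ be the variation of $K_{\sigma[r]}$ when $\dot s=w\phi$. The adjoint of $L$ with respect to $dA_\sigma$ is
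$$L^*\psi=a^{ij}\big((\nabla_\sigma^2\psi)_{ij}+\varepsilon\psi\,\sigma_{ij}\big),\qquad a=r^{-2}\big((\operatorname{tr}_\sigma h)\sigma-h\big)>0 .$$
If $\varepsilon=-1$, then $L$ is invertible. If $\varepsilon=1$ and $\Sigma=\Sp$, its kernel has dimension $3$, and its range is the orthogonal complement of the three components of $\Theta$.
\end{lemm}

\begin{proof}
Move the graph with normal speed $\phi$ in the fixed ambient space. Then $s$ changes by $w\phi$, the projection to $\Sigma$ changes by a vector field $Z$, and the induced metric changes by $2\phi h$. Compare this with the variation of $g=ds^2+r^2\sigma[r]$, which is zero. We obtain
$$\dot\sigma=\mathcal L_Z\sigma-2r^{-2}\phi h .$$
The first term does not change the constant curvature. For a symmetric tensor $q$, the variation of $K_\sigma$ is $\frac12(\operatorname{div}\operatorname{div}q-\Delta\operatorname{tr}q-\varepsilon\operatorname{tr}q)$. Integration by parts gives the formula for $L^*$.

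The scalar elliptic operator $L$ has index zero. For $\varepsilon=-1$, $L^*$ is injective by the maximum principle. For $\varepsilon=1$, the components of $\Theta$ lie in $\ker L^*$. Conversely, an element of $\ker L^*$ extends to a solution of a uniformly elliptic equation $a^{ij}u_{ij}=0$ in $\R^3$ which is homogeneous of degree one. Such solutions are linear, by Alexandrov's theorem in the form given in \cite{HNY}.
\end{proof}

\begin{prop}\label{manifold}
For any warped product \eqref{metric}, $\mathcal M(g)$ is a smooth $3$-manifold. For the family \eqref{AdS}, the pairs $(m,r)$ with $r$ an admissible solution of \eqref{darboux} form a smooth $4$-manifold, with boundary at $m=0$, on which $m$ is a submersion.
\end{prop}

\begin{proof}
Fix a solution, with its map $\Theta$. By Lemma \ref{adjoint}, the implicit function theorem in H\"older spaces applies to the equation
$$K_{\sigma[r]}=1+v\cdot\Theta$$
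for the pair $(r,v)$, $v\in\R^3$. Its nearby solutions are smooth. They form a $3$-manifold, which depends smoothly on $m$.

It remains to see that $v=0$. The Kazdan--Warner identity \cite{KW} says that $\int\xi(K_{\sigma[r]})\,dA_{\sigma[r]}=0$ for every conformal vector field $\xi$ of $\sigma[r]$. The uniformization depends continuously on the metric, so there are such fields $\xi_i$ close to the gradients of the components $\Theta^i$. The matrix $\int\xi_i(\Theta^j)\,dA_{\sigma[r]}$ is close to $\frac{8\pi}{3}I$ and annihilates $v$. Hence $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(b)]
By part (a), $r\mapsto(r(p),dr(p))$ is a continuous injection of the $3$-manifold $\mathcal M(g)$ into $\R^3$. The claim follows from invariance of domain.
\end{proof}

\section{The closedness}

The curvature estimate in the next proposition is a case of the theorem of Guan and Lu \cite{GL}. The proof is short for surfaces, and we include it to cover both signs of $\varepsilon$.

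\begin{prop}\label{compact}
Let $f^2=\varepsilon+\kappa r^2-2m/r$, where $m$ is bounded, and let $g$ vary in a $C^\infty$ compact set. For any $c>0$, the admissible solutions of \eqref{darboux} with
$$c\le r\le 1/c,\qquad f(r)\ge c,\qquad\det h\ge c$$
form a $C^\infty$ compact set.
\end{prop}

\begin{proof}
Put $\psi=\det h$, which is bounded by \eqref{gauss2}. Let $k_1\ge k_2$ be the principal curvatures. Consider a maximum point of $\log k_1+\beta\Phi$, with $\beta$ to be chosen. We may assume that $k_1$ is large there, so $k_2\le1$. Use an orthonormal frame which diagonalizes $h$ at the point and is parallel along the geodesics issuing from it. Then $\log h_{11}+\beta\Phi$ has a maximum as well, and
$$h_{11,i}=-\beta k_1\Phi_i .$$
Below, only the constants written $C_\beta$ depend on $\beta$.

The Codazzi and Ricci identities give $h_{12,1}=h_{11,2}+O(1)$ and $h_{11,22}=h_{22,11}+O(k_1)$. Since $\psi$ is $K$ minus the ambient curvature of the tangent plane, we have $|\psi_1|\le Ck_1$ and $|\psi_{11}|\le Ck_1^2+C_\beta k_1$. Differentiating $\det h=\psi$,
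\begin{gather*}
k_2h_{11,1}+k_1h_{22,1}=\psi_1,\\
k_2h_{11,11}+k_1h_{22,11}=\psi_{11}+2h_{12,1}^2-2h_{11,1}h_{22,1}.
\end{gather*}
The first equation gives $|h_{22,1}|\le C_\beta$. The second then gives
$$k_2h_{11,11}+k_1h_{11,22}\ge 2h_{12,1}^2-Ck_1^2-C_\beta k_1 .$$
Apply $k_2\nabla_{11}+k_1\nabla_{22}$ to $\log h_{11}+\beta\Phi$ and use \eqref{hess}:
$$0\ge\frac{2h_{12,1}^2-h_{11,2}^2}{k_1}-Ck_1-C_\beta+\beta\big(f(k_1+k_2)-2\varphi\psi\big)\ge(\beta c-C)k_1-C_\beta .$$
For large $\beta$ this bounds $k_1$.

So $h$ is bounded above and below, and $\varphi\ge c$ by Lemma \ref{star}. By \eqref{hess}, $\Phi$ is bounded in $C^2$, and the equation $\det_g(fg-\nabla^2\Phi)=\varphi^2\psi$ is uniformly elliptic. The Evans--Krylov and Schauder estimates \cite{GT} bound all higher derivatives. The lower bounds for $h$ and $\varphi$ show that limits are admissible.
\end{proof}

\section{The existence around the horizon}

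By \eqref{gauss2}, ellipticity can be lost only if the surface comes close to the black hole. We exclude this by means of Blaschke's affine isoperimetric inequality \cite{Schn}. It says that a smooth convex body in $\R^3$, with volume $\tilde V$ and Gauss curvature $\tilde K$, satisfies
\begin{equation}\label{blaschke}
\Big(\int\tilde K^{1/4}\,d\tilde A\Big)^2\le12\pi\tilde V .
\end{equation}
In this section $f$ is given by \eqref{AdS}. A \emph{centered solution} is an admissible solution of \eqref{darboux} which satisfies \eqref{center}. Put
$$f_0=\sqrt{1+\kappa r^2},\qquad U(r)=\sqrt\kappa+\int_r^\infty\frac{dt}{t^2f(t)} .$$
For $m=0$ we have $U=f_0/r$. In general $f\le f_0$, so
\begin{equation}\label{Ulow}
rU\ge f_0\ge\max(1,f).
\end{equation}
The inequality $f\le f_0$ also says that $\bar g$ dominates the metric of the space form $m=0$. Every point of the surface is joined to the point on the opposite ray by a curve of length at most $d$. So its distance to the origin in the space form is at most $d$. Thus $r$ is bounded above independently of $m$, and
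\begin{equation}\label{rup}
f_0(r)\le\lambda\quad\text{on the surface.}
\end{equation}

\begin{lemm}\label{inradius}
If a centered solution satisfies $rU\le\Lambda$, then
$$\min r\ge\frac{1}{12\pi\Lambda^5A}\Big(\int(\det h)^{1/4}dA\Big)^2 .$$
Moreover, for every $\epsilon>0$ the set $\{r<\epsilon\}$ has area at most $4\pi\Lambda^3\epsilon^2$.
\end{lemm}

\begin{proof}
Consider the Euclidean surface $\tilde X=\Theta/U$. By \eqref{Ulow},
$$\nabla_\sigma^2U+U\sigma\ \ge\ \nabla_\sigma^2U+r^{-1}f\sigma\ >\ 0 ,$$
so it bounds a convex body. Formula \eqref{graph} applies to $\tilde X$, with $f$ replaced by $1$ and $r$ by $1/U$. Comparing the two versions of \eqref{graph}, we get $d\tilde A\le dA\le\Lambda^3d\tilde A$ and
$$\tilde K^{1/4}d\tilde A=U^{-2}\big(\det{}_\sigma(\nabla_\sigma^2U+U\sigma)\big)^{1/4}dA_\sigma\ge\Lambda^{-2}(\det h)^{1/4}dA .$$
By \eqref{blaschke},
\begin{equation}\label{vlow}
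12\pi\tilde V\ge\Lambda^{-4}\Big(\int(\det h)^{1/4}dA\Big)^2 .
\end{equation}

Let $\tilde\rho\,e$, with $|e|=1$, be a point of $\tilde X$ nearest to the origin. Then $\tilde\rho\le\min r$. By convexity $u=\tilde\rho-e\cdot\tilde X$ is nonnegative. The divergence theorem, \eqref{Ulow} and \eqref{center} give
$$\tilde V\le\int u\,d\tilde A\le\int u\,rU\,dA=\tilde\rho\int rU\,dA-e\cdot\int r\Theta\,dA\le\Lambda A\min r .$$
With \eqref{vlow} this proves the first claim. For the second, note that $|\tilde X|\le r$, and that the part of a convex surface inside a ball of radius $\epsilon$ has area at most $4\pi\epsilon^2$.
\end{proof}

\begin{lemm}\label{barrier}
Assume \eqref{mass}, and let $r$ be a centered solution. If $\min r\ge\ell/5$, or if $m=0$, then
$$\min r\ge0.22\,\ell,\qquad\det h\ge D/2,\qquad f^2\ge0.98 .$$
\end{lemm}

\begin{proof}
The Gauss--Bonnet theorem and the area comparison for $K>-\kappa$ give
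$$DA\le4\pi+\kappa A\le4\pi+2\pi(\lambda-1)\le4\pi\lambda .$$
So $D\ell^2\le1$. For all $t\ge\min r$ it follows from \eqref{mass} that
$$\frac{2m}{t^3}\le\frac D2,\qquad\frac{2m}{t}\le\frac{D\ell^2}{50}\le\frac1{50}.$$
The first inequality and \eqref{gauss2} give $\det h\ge D/2$. The second gives $f(t)^2\ge0.98f_0(t)^2$. By \eqref{rup} we may therefore take $\Lambda=\lambda/\sqrt{0.98}$ in Lemma \ref{inradius}. Hence
$$\min r\ge\frac{(0.98)^{5/2}\sqrt{D/2}\,A}{12\pi\lambda^5}=\frac{(0.98)^{5/2}}{3\sqrt2}\,\ell>0.22\,\ell .$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $m_1>0$ satisfy \eqref{mass}. Let $\mathcal S$ be the set of pairs $(m,r)$ such that $0\le m\le m_1$ and $r$ is an admissible solution with $\min r>\ell/5$. By Proposition \ref{manifold} it is a $4$-manifold, with boundary at $m=0$ and $m=m_1$. Normalize $\Theta$ to preserve orientation and to send a fixed point and direction to a fixed point and direction. Then
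$$\mathbf c(m,r)=\int r\Theta\,dA$$
is a smooth map $\mathcal S\to\R^3$. By Lemma \ref{barrier} and Proposition \ref{compact}, its zero set is compact.

Consider $m=0$. The theorems of Nirenberg and Pogorelov \cite{N,P} give a strictly convex isometric embedding $X$ of $g$ in the space form of curvature $-\kappa$. It is unique up to isometry. So the admissible solutions are parametrized diffeomorphically by the choice of an origin $o$ inside $X$. The function
$$\mathcal E(o)=\int\Phi_o(X)\,dA,$$
where $\Phi_o$ is the function $\Phi$ centered at $o$, is proper on the space form and has positive definite Hessian. Its gradient is $-\int r\Theta\,dA$. By convexity of $X$ this can vanish only at points strictly inside $X$. So there is exactly one centered solution for $m=0$, and it is a nondegenerate zero of $\mathbf c(0,\cdot)$. It belongs to $\mathcal S$ by Lemma \ref{barrier}.

Suppose that $\mathbf c$ has no zero with $m=m_1$. Choose a relatively compact neighborhood $\mathcal N$ of $\mathbf c^{-1}(0)$ in $\mathcal S$ which misses $\{m=m_1\}$. For a small regular value $v$, the set $\mathbf c^{-1}(v)\cap\mathcal N$ is a compact $1$-manifold with exactly one boundary point. This is impossible, and existence follows.

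For uniqueness we need a lower bound for \emph{all} centered solutions. If $t\ge r>r_h$, then $2m<rf_0(r)^2$ gives $f(t)^2\ge1-r/t$. Hence $rU\le\sqrt\kappa\,r+2\le3\lambda$ on the surface. Choose $\epsilon>0$ with $4\pi(3\lambda)^3\epsilon^2\le A/2$, and let $2m\le D\epsilon^3/2$. By \eqref{gauss2} and the second part of Lemma \ref{inradius}, $\det h\ge D/2$ on a set of area at least $A/2$. The first part then bounds $\min r$ below by a positive constant independent of $m$. For still smaller $m$, Proposition \ref{compact} applies. So, as $m\to0$, all centered solutions converge to the centered solution for $m=0$. That zero of $\mathbf c$ is nondegenerate, and the implicit function theorem gives uniqueness.
\end{proof}

\section{Surfaces of higher genus}

\begin{proof}[Proof of Theorem \ref{genus}]
We must show that \eqref{darboux}, with $\varepsilon=-1$ and $\kappa=1$, has exactly one admissible solution. Write $\min K=-1/r_1^2$, so that $r_1>r_h$.

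At a minimum point of a solution $r$, we have $w=1$ and $0<h\le r^{-1}fg$ by \eqref{hess}. So \eqref{gauss} gives $K\le-1/r^2$ there. Thus $r\ge r_1$ everywhere, and by \eqref{gauss2}
$$\det h\ge-\frac1{r_1^2}+1-\frac{2m}{r_1^3}=\frac{f(r_1)^2}{r_1^2}>0 .$$
Since $g\ge r^2\sigma[r]$, the area of $g$ is at least $2\pi|\chi(\Sigma)|(\min r)^2$. The oscillation of $s$ is at most the diameter of $g$. So $r$ is also bounded above.

The set of metrics with $K>-1/r_h^2$ is path connected. Indeed, scale two of them by a large constant and join the results by a segment. Take a path $g_t$ in this set from $g$ to a metric of constant curvature $-1/r_0^2$. By Proposition \ref{compact}, the pairs $(t,r)$ with $r$ an admissible solution for $g_t$ form a compact set. By Lemma \ref{adjoint}, this set is locally a graph over $t$. So the number of solutions does not depend on $t$.

For the metric of constant curvature, $r\equiv r_0$ is an admissible solution, and we have shown that every solution satisfies $r\ge r_0$. At a maximum point of $r$ we have $h\ge r^{-1}fg$. So $K\ge-1/r^2$ there, that is, $r\le r_0$. The number of solutions is therefore one.

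Finally, a metric of constant curvature $K\le-1/r_h^2$ has area at most $2\pi|\chi(\Sigma)|r_h^2$. Every graph with $r>r_h$ has larger area. So the bound is sharp.
\end{proof}

\section{An example}\label{secex}

We show that \eqref{mass} has the optimal form in Schwarzschild space. Let $\kappa=0$ and scale so that $D=1$. Then $\ell=A/4\pi$ lies in $(0,1]$, and \eqref{mass} reads $2m\le\ell^3/250$.

\begin{prop}
Let $0<a<1$ and $2m>a^3$. There are metrics on $\Sp$ with $\min K=1$ and with $\ell$ arbitrarily close to $a$ which have no strictly convex isometric embedding enclosing the horizon of the Schwarzschild space of mass $m$.
\end{prop}

\begin{proof}
We smooth the tips of a spindle of curvature one. Let $\chi$ be a smooth nonincreasing function with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. For small $\epsilon>0$, let $g_\epsilon$ be the double, across $\varrho=a$, of the disc
$$\frac{d\varrho^2}{G(\varrho)}+\varrho^2d\theta^2,\qquad G=a^2-\varrho^2+(1-a^2)\,\chi(\varrho^2/\epsilon^2),\qquad0\le\varrho\le a .$$
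This is a smooth metric on $\Sp$. Its curvature is $K=-G'/(2\varrho)\ge1$, with equality for $\varrho\ge\epsilon$. Its area tends to $4\pi a$ as $\epsilon\to0$.

Suppose that $g_\epsilon$ has such an embedding, and put $\rho=\min r>2m$. The diffeomorphism $\Theta$ has Lipschitz constant at most $1/\rho$. It maps some parallel to a curve which bisects the area of the unit sphere, and this curve has length at least $2\pi$. The parallels have length at most $2\pi a$. Hence $\rho\le a$.

Within distance $O(\epsilon)$ of a minimum point of $r$ there is a point with $K=1$. At that point $r\le\rho+O(\epsilon)$, and $w\ge\rho/r\ge1-O(\epsilon)$ by Lemma \ref{star}. So \eqref{gauss2} gives
$$0<\det h\le1-\frac{2m}{a^3}+O(\epsilon).$$
This is false for small $\epsilon$.
\end{proof}

\end{document}
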